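# Parallel Carathéodory Reduction in Cube-Root Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Replacing a nonnegative solution of a linear system by a basic one is a routine step in optimization, numerical integration, and data reduction. The classical method removes one variable after another, so $d$ equations lead to a chain of about $d$ dependent steps. We show that such a chain is not necessary. Our Las Vegas algorithm finds an exact basic solution with polynomial work and span $\tilde O(d^{1/3})$. The bound counts arithmetic operations and holds for all real inputs, with no assumption on conditioning or degeneracy. The algorithm also moves from any point of a polytope with $n$ inequalities to a vertex in span $\tilde O(n^{1/3})$. If $(1+\varepsilon)d$ nonzero entries are acceptable, span $\tilde O(1/\varepsilon)$ suffices and all equations still hold exactly.

**Keywords:** Carathéodory's theorem, basic feasible solution, crossover, recombination, parallel algorithm, PRAM

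## 1 Introduction

Carathéodory's theorem [7] says that a nonnegative combination of vectors in $\mathbb R^d$ can be rewritten using a linearly independent subset of them. Its algorithmic form compresses measures while preserving their moments [3, 16], builds exact coresets [19], and turns the output of an interior point method into a vertex [20].

The usual proof follows a kernel direction until a coefficient vanishes, and then repeats. Each step parallelizes well, but the next direction depends on which coefficient vanished. To our knowledge, it has been open whether any algorithm with polynomial work has span sublinear in $d$. We give such an algorithm.

The input is a matrix $A\in\mathbb R^{d\times N}$ with $d\le N$ and a vector $x\ge0$. A *reduction* of $x$ is a vector $x'\ge0$ with $Ax'=Ax$ and $\operatorname{supp}x'\subseteq\operatorname{supp}x$. We study four problems.

- **CAR–B:** Find a *basic* reduction, i.e., one whose support indexes linearly independent columns.
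- **CAR–O:** Given a linear *objective*, find a basic reduction of no larger cost, or a feasible ray along which the cost decreases.
- **CAR–S:** Given $0<\varepsilon\le1$, find a *sparse* reduction with at most $(1+\varepsilon)d$ nonzero entries.
- **CAR–V:** Given a point of a polyhedron that has $n$ inequalities and contains no line, find a *vertex*.

| Problem | § | Classical method | This paper |
|---|---|---|---|
| CAR–V | 6 | $\tilde O(n)$ | $\tilde O(n^{1/3})$ |
| CAR–B, CAR–O | 6 | $\tilde O(d)$ | $\tilde O(d^{1/3})$ |
| CAR–S | 7 | $\tilde O(d)$ | $\tilde O(1/\varepsilon)$ |

*Table 1: Span with polynomial work. The new bounds hold with high probability, and the output is always correct.*

Table 1 lists the bounds. They are asymptotic: the hidden polylogarithmic factors and the degree of the work bound are large. We reach polylogarithmic span for CAR–S with constant $\varepsilon$, but not for CAR–B.

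**Outline and Contributions.** Section 2 fixes the model and collects tools, and Section 3 reviews earlier work. The core task is to make many of the $n$ inequalities of a $k$-dimensional polyhedron tight at once.

Section 4 constructs a distribution of *patches*. A patch is a ball of logarithmic codimension inside the boundary of the polyhedron. We arrange that a random patch has almost no effect on any fixed direction.

Section 5 draws $s$ patches and combines them. Up to logarithmic factors, only $n(s/k)^2$ inequalities are affected substantially by more than one patch. A small correction makes each of these depend on at most two variables, and we solve the resulting system combinatorially. The squared lengths of the corrections sum to about $n(s/k)^3$, which allows $s\approx k/n^{1/3}$. Sections 6 and 7 derive the bounds of Table 1.

## 2 Preliminaries

We write $1..n$ for $\{1,\dots,n\}$ and $\Pi_U$ for the orthogonal projection onto $U$. For $U\subseteq W$, let $W\ominus U=W\cap U^\perp$. Norms are Euclidean or spectral, and $\|\cdot\|_F$ is the Frobenius norm. We set $\ell=\ln n$ and assume that $n$ exceeds a suitable constant. The notation $\tilde O$ hides factors polylogarithmic in the input dimensions.

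### 2.1 Model and Parallel Linear Algebra

We use a CREW PRAM with unit-cost real arithmetic, square roots, and comparisons that can draw uniform and normal variates. *Work* is the number of operations and *span* is the parallel time. We call a computation *fast* if it has polynomial work and polylogarithmic span. Ranks, solutions of linear systems, projections, and orthonormal bases can all be computed fast [4, 11].

We also use *spectral splitting*. Its input is a symmetric matrix $M$ of order at most $n$, a threshold $\lambda$, and a tolerance that is at least $(\|M\|+|\lambda|)/n^{O(1)}$. Its output is the span of the eigenvectors with eigenvalue above $\lambda$ of some symmetric matrix within the tolerance of $M$.

This is one step of spectral bisection (see, e.g., [1]). Shift $\lambda$ slightly into an inverse-polynomial gap of the spectrum, approximate the spectral projection by $O(\ell)$ Newton steps for the matrix sign function, and apply it to a Gaussian matrix whose number of columns is the rank. The procedure is fast and fails with probability at most $n^{-10}$.

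### 2.2 A Normal Form for Polyhedra

Given a point of a polyhedron without lines, restrict to the affine space on which all currently tight inequalities stay tight. Let $k$ be its dimension. Moving the point to the origin and dividing the other inequalities by their slacks gives
$$P=\{z\in\mathbb R^k:\langle a_i,z\rangle\le1\text{ for all }i\},$$
with at most $n$ *rows* $a_i$ that span $\mathbb R^k$. The point is a vertex exactly when $k=0$. Moving to $z\in P$ lowers $k$ by the rank of the rows that are tight at $z$. A *classical step* moves along a nonzero row until some row is tight, and lowers $k$ by at least one.

Cohen, Cousins, Lee, and Yang [9] use $O(\ell)$ rounds of leverage score computations to find weights $w_i\ge0$ with $\sum_iw_i=k$ and $a_j^\top(\sum_iw_ia_ia_i^\top)^{-1}a_j\le2$ for all $j$. After a fast change of coordinates, we thus have $\sum_iw_ia_ia_i^\top=\mathrm{Id}$ and $\|a_i\|^2\le2$. For nonzero rows, set $u_j=a_j/\|a_j\|$ and $\pi_j=w_j\|a_j\|^2/k$. Then
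$$\sum_j\pi_j=1,\qquad \sum_j\pi_ju_ju_j^\top=\frac{\mathrm{Id}}k,\qquad\sum_{j:\,\|a_j\|^2\ge1/2}\pi_j\ge\frac12.\tag{1}$$

### 2.3 Probabilistic Tools

Fix $\sigma=1/\ell$. Let $\gamma_W$ be the centered normal distribution on a subspace $W$ with variance $\sigma^2$ in every direction. We write $H$ for entropy and $\mathrm{KL}$ for relative entropy.

**(F1)** If a distribution $\nu$ on $W$ has mean $m$ and covariance eigenvalues $\sigma^2\lambda_r$, then
$$\mathrm{KL}(\nu\|\gamma_W)\ge\frac{\|m\|^2}{2\sigma^2}+\frac12\sum_r(\lambda_r-1-\ln\lambda_r).$$
This holds because normal distributions maximize entropy for a given covariance. Note that $\lambda-1-\ln\lambda\ge(\sqrt\lambda-1)^2$.

**(F2)** Condition $\gamma_W$ on a convex set $K$ of positive measure, and let $m$ and $\Sigma$ be the resulting mean and covariance. Then $\Sigma\preceq\sigma^2\mathrm{Id}$ [6]. Moreover, the closure of $K$ contains all $m+v$ with $v^\top\Sigma^{-1}v\le1$. This follows by applying to each supporting halfspace the fact that the standard deviation of a nonnegative log-concave variable is at most its mean [15].

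**(F3)** Suppose $I$ and $I'$ take values in $1..n$, and the laws of $(I,Y)$ and $(I',Y')$ have total variation distance at most $\beta\le1/2$. Then $|H(I\mid Y)-H(I'\mid Y')|=O(\beta\ln(n/\beta))$. To see this, write both laws as mixtures with a common part of weight $1-\beta$.

**(F4)** Let $Z_c$ be independent positive semidefinite matrices of order at most $n^2$ with $\|Z_c\|\le R$ and $\|\sum_c\mathbf EZ_c\|\le R$. Then $\|\sum_cZ_c\|=O(R\ell)$, both in expectation and with probability $1-n^{-10}$ [25, Theorem 1.1]. This includes the scalar case.

## 3 Related Work

### 3.1 Exact Reduction (Problems CAR–B and CAR–S)

Earlier research has concentrated on sequential time and space. Beling and Megiddo [2] accelerate the classical method with fast matrix multiplication. Litterer and Lyons [16] and Maalouf, Jubran, and Feldman [19] reduce a long input to logarithmically many instances with $O(d)$ columns. Cosentino, Oberhauser, and Abate [10] give a randomized method with good average behavior, and Bělík, Chan, and Narayan [3] give a streaming variant. None of these bounds the span on $2d$ columns by $o(d)$. Approximate Carathéodory theorems (e.g., [21]) allow much smaller supports but do not preserve $Ax$.

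### 3.2 Linear Programming (Problems CAR–O and CAR–V)

Linear programming is P-hard [12], but this does not transfer directly to our problems, where a feasible point is given and we may choose the vertex. Megiddo [20] studies the passage from optimal solutions to optimal bases. One can also find a vertex by an interior point method [23]. This takes $O(\sqrt n\,L)$ iterations, where the precision parameter $L$ can be linear in the dimension even for matrices with small integer entries.

### 3.3 Techniques

Taking Gaussian steps while freezing selected directions is reminiscent of Lovett and Meka [17]. Using entropy to bound the number of conditioning steps follows Raghavendra and Tan [22] and Eldan [13]. Our estimate for a random Gram matrix uses the decoupling method of Bourgain and Tzafriri [5] and Tropp [24]. Section 5.3 combines Luby's marking rule [18] with a halving argument in the style of Clarkson [8].

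## 4 Large Patches in Many Directions

A *slice* is an affine subspace $o+W$ with a distinguished point $o$. It is *central* if $|\langle a_i,o\rangle|\le1/10$ for all $i$. A *patch of radius $\mu$* in the slice consists of a vector $y\in W$ and a subspace $U\subseteq W$ such that the ball
$$\{o+y+v:\ v\in W\ominus U,\ \|v\|\le\mu\}$$
lies in $P$ and some row is tight on all of it.

We want patches whose spaces $U$ have small dimension and are spread evenly over $W$. We first obtain small dimension and then repair the spread.

### 4.1 Patches from Ray Shooting

Let $\zeta=\ell^{-9}$. An index $j$ is *active* in $W$ if $\|a_j\|^2\ge1/2$ and $\|u_j-\Pi_Wu_j\|\le\zeta$. Its *cluster* is $C_j=\{i:\langle a_i,u_j\rangle\ge1/5\}$, which does not depend on the slice.

Fix a central slice and an active $j$. Put $u=\Pi_Wu_j$ and $\alpha_i=\langle a_i,u\rangle$. Then $\alpha_j\ge2/3$, $\alpha_i\ge1/6$ for $i\in C_j$, and $\alpha_i\le1/4$ for $i\notin C_j$. For $g\in W$ and $i\in C_j$, define
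$$t_i(g)=\frac{1-\langle a_i,o+g\rangle}{\alpha_i},\qquad t(g)=\min_{i\in C_j}t_i(g).$$
Let $I(g)$ be the least minimizing index. It is the first row of the cluster that we hit on the line through $o+g$ in direction $u$.

If $\|g\|\le1/20$, all numerators lie in $[0.8,1.2]$. A row outside the cluster then has value at most $0.2+1.8/4<1$ at the hit point. Hence
$$\|g\|\le1/20\quad\Longrightarrow\quad0<t(g)\le1.8\ \text{ and }\ o+g+t(g)u\in P.\tag{2}$$

The *cells* $K_i=\{g:I(g)=i\}$ are convex and invariant under translation along $u$. Let $p_i=\gamma_W(K_i)$. We draw polynomially many points from $\gamma_W$ and call a cell *frequent* if its empirical frequency $\tilde p_i$ is at least $n^{-2}$.

For each frequent cell, we estimate the conditional mean $m$ and covariance $\Sigma$, and apply spectral splitting at $\sigma^2/2$. This gives a vector $\tilde m$ and a subspace $T$, which is spanned by the eigenvectors with eigenvalue at most $\sigma^2/2$ of a matrix $\tilde\Sigma$. Let $\eta=n^{-20}$. By Chebyshev's inequality, polynomially many points ensure that, with probability $1-1/n$, all estimates for all $j$ are *accurate*:
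$$|\tilde p_i-p_i|\le\eta,\qquad\|\tilde m-m\|\le\eta\sigma,\qquad\|\tilde\Sigma-\Sigma\|\le\eta\sigma^2.$$
The patch of $(j,i)$ is
$$y=\tilde m+t_i(\tilde m)u,\qquad U=T+\operatorname{span}(\Pi_Wa_i),$$
and its *weight* is $\pi_j\tilde p_i$.

**Lemma 1.** *With accurate estimates, every frequent cell satisfies the following.*

1. *$(y,U)$ is a patch of radius $\sigma/4$ with $\|y\|\le2$ and $\dim U=O(\ell)$.*
2. *$\|\Pi_Tu\|\le2\eta$, and $v^\top\Sigma v\le\sigma^2(1+2\eta-\|\Pi_Tv\|^2/2)$ for all unit vectors $v\in W$.*
3. *$\mathbf E[t(g)^2\mid I(g)=i]=O(1)$ for $g\sim\gamma_W$.*

*Proof.* The conditional distribution on $K_i$ has relative entropy $\ln(1/p_i)\le3\ell$. By (F1), $\|m\|\le\sigma\sqrt{6\ell}=o(1)$, only $O(\ell)$ eigenvalues of $\Sigma$ are below $3\sigma^2/4$, and none is below $n^{-7}\sigma^2$. Thus $\dim T=O(\ell)$ and $\Sigma\succeq\tilde\Sigma/2$.

Let $v\in W\ominus U$ with $\|v\|\le\sigma/4$. Then $v^\top\Sigma^{-1}v\le4\|v\|^2/\sigma^2\le1/4$. Since $\|\Sigma^{-1/2}(\tilde m-m)\|=o(1)$, (F2) places $\tilde m+v$ in the closure of $K_i$. As $v\perp a_i$, we get $t(\tilde m+v)=t_i(\tilde m)$. Now (2) gives the first claim.

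Translation invariance gives $\Sigma u=\sigma^2u$. Hence $\frac{\sigma^2}2\|\Pi_Tu\|\le\|(\sigma^2\mathrm{Id}-\tilde\Sigma)u\|\le\eta\sigma^2$. The variance bound follows from the definition of $T$ and from $\tilde\Sigma\preceq(1+\eta)\sigma^2\mathrm{Id}$.

Finally, $t$ is affine on $K_i$. Its mean is at most $1.8$ in absolute value by (2), and its variance is $O(\sigma^2)$ by (F2). ∎

### 4.2 Removing Shared Directions

Many patches may use the same direction. We then fix the coordinate in that direction at a random value and start again in the smaller slice. New shared directions can appear. However, each such step reveals information about which rows are hit, and a row index carries only $\ell$ nats.

**Algorithm 1.** Start with $o=0$ and $W=\mathbb R^k$. Perform at most $\ell^4$ rounds of the following.

1. Abort if the slice is not central. Compute the patches for all active $j$ and all frequent cells.
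2. Let $M$ be the weighted sum of the matrices $\Pi_U+yy^\top$. Split $M$ on $W$ at $\ell^{24}/k$ with tolerance $\ell^{24}/(2k)$. Call the resulting subspace $\Delta$, and let $W'=W\ominus\Delta$.
3. Call a patch *clean* if its index $j$ is active in $W'$, $\|\Pi_\Delta\tilde m\|\le\sigma/\ell$, and $\|\Pi_\Delta\Pi_T\|\le1/2$.
4. If the clean patches have total weight at least $1/8$, stop. Otherwise, add a fresh variate from $\gamma_\Delta$ to $o$ and replace $W$ by $W'$.

**Theorem 2.** *Let $\mu=1/(10\ell)$ and $\kappa=\ell^{27}/k$. With probability $1-o(1)$, a fast computation yields a central slice and an explicit distribution over patches of radius $\mu$ in it such that*
$$y\in U,\qquad\|y\|\le3,\qquad\dim U=O(\ell),\qquad\mathbf E\,\Pi_U\preceq\kappa\,\mathrm{Id}.$$

We first show a lemma on the effect of one round.

**Lemma 3.** *Consider a round with accurate estimates that does not stop, and let $j$ be active in $W'$. Let $\bar p$ be the total probability of the frequent cells of $j$ whose patches are not clean. In expectation over the update of $o$, the entropy of the hit row for $j$ decreases by at least $\bar p/(18\ell^2)-O(\ell^{-3})$.*

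*Proof.* Let $\delta=\Pi_\Delta u$ and $u'=u-\delta$, so $\|\delta\|\le\zeta$. Define $t'$ and $I'$ on $W$ like $t$ and $I$, but with direction $u'$. For $g\sim\gamma_W$, the old entropy is $H(I(g))$ and the expected new entropy is $H(I'(g)\mid\Pi_\Delta g)$.

To compare the two directions, consider $\varphi(g)=g+t(g)\delta$. We have
$$g+t(g)u=\varphi(g)+t(g)u'.$$
At the corresponding point of the slice, all rows of the cluster hold, and exactly the minimizers are tight. Hence $t'(\varphi(g))=t(g)$ and $I'(\varphi(g))=I(g)$. By symmetry, $\varphi$ is a bijection of $W$ with inverse $g'\mapsto g'-t'(g')\delta$. On $K_i$ it is affine with determinant $1-\langle a_i,\delta\rangle/\alpha_i=1+O(\zeta)$.

Since $\mathbf E\max_i\langle a_i,g\rangle^2=O(\sigma^2\ell)$, we have $\mathbf E\,t(g)^2=O(1)$. A change of variables and the Cauchy–Schwarz inequality give
$$\mathrm{KL}(\varphi(g)\|\gamma_W)=\mathbf E\left[\frac{2t(g)\langle g,\delta\rangle+t(g)^2\|\delta\|^2}{2\sigma^2}\right]+O(\zeta)=O(\zeta/\sigma)=O(\ell^{-8}).\tag{3}$$

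Put $Y=\Pi_\Delta\varphi(g)$. By Pinsker's inequality, the laws of $(I'(g),\Pi_\Delta g)$ and $(I(g),Y)$ have total variation distance $O(\ell^{-4})$. By (F3), the expected decrease in entropy is therefore within $O(\ell^{-3})$ of
$$H(I)-H(I\mid Y)=\sum_ip_i\,\mathrm{KL}\big((Y\mid I=i)\,\|\,\gamma_\Delta\big)-\mathrm{KL}(Y\|\gamma_\Delta).$$
The last term is $O(\ell^{-8})$ by (3).

Consider a frequent cell $i$ whose patch is not clean. There is a unit vector $v\in\Delta$ with $\langle v,\tilde m\rangle>\sigma/\ell$ or with $\|\Pi_Tv\|>1/2$. Conditioned on $I=i$, the mean or the standard deviation of $\langle v,g\rangle$ thus differs by at least $\sigma/(2\ell)$ from $0$ or $\sigma$, respectively. The second case uses Lemma 1(2).

Passing to $\langle v,Y\rangle=\langle v,g\rangle+t(g)\langle v,\delta\rangle$ changes both quantities by only $O(\zeta)$, by Lemma 1(3). A deviation of $\sigma/(3\ell)$ remains. Projecting onto $v$ and applying (F1) bounds the relative entropy for this cell from below by $1/(18\ell^2)$. ∎

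*Proof (Theorem 2).* We first show that Algorithm 1 stops with probability $1-o(1)$.

The spaces $\Delta$ of different rounds are orthogonal. Thus $\langle a_i,o\rangle$ is a martingale with conditionally normal increments of total variance at most $2\sigma^2$. Some slice fails to be central with probability at most $2n\,e^{-\ell^2/400}=o(1)$. Some estimate is inaccurate with probability at most $\ell^4/n$.

Since $\operatorname{tr}M=O(\ell)$, each $\Delta$ has dimension $O(k/\ell^{23})$. Hence $W'$ always has codimension $O(k/\ell^{19})$. By (1) and Markov's inequality, the indices with $\|u_j-\Pi_{W'}u_j\|>\zeta$ have $\pi$-mass $O(\ell^{-19}/\zeta^2)=o(1)$. The patches whose index is active in $W'$ therefore have weight at least $1/2-o(1)$. If the round does not stop, those among them that are not clean satisfy $\sum\pi_jp_i\ge1/4$.

Let $\Phi$ be the sum, over all active $j$, of $\pi_j$ times the entropy of the hit row. Set $\Phi=0$ after an abort or an inaccurate estimate. Then $0\le\Phi\le\ell$. By Lemma 3, every round that continues lowers $\Phi$ by $\Omega(\ell^{-2})$ in expectation. The expected number of such rounds is $O(\ell^3)$, so the limit $\ell^4$ is reached with probability $o(1)$.

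It remains to move the clean patches into the slice $o+W'$. We claim that
$$\|v\|=O(\|\Pi_{W'}v\|)\quad\text{for all }v\in U.\tag{4}$$
Write $v=\beta\,\Pi_Wa_i+f$ with $f\in T$, and let $\rho=\|\Pi_{W'}v\|$. Taking the inner product with $u$ gives $|\beta|/6\le\rho+\zeta\|v\|+2\eta\|f\|$. Cleanliness gives $\|f\|/2\le\|\Pi_{W'}f\|\le\rho+\sqrt2|\beta|$. Together with $\|v\|\le\sqrt2|\beta|+\|f\|$, these inequalities imply (4).

Let $U'=\Pi_{W'}U$, so that $W'\ominus U'=W'\cap U^\perp$. By (4), the map $\Pi_{W'}:U\to U'$ has an inverse of norm $O(1)$. So does its adjoint $\Pi_U:U'\to U$. Choose $e\in U'$ with $\Pi_Ue=\Pi_U\Pi_\Delta y$, and put $y'=\Pi_{W'}y+e$. Then $y'-y\perp U$ and
$$\|y'-y\|=O(\|\Pi_\Delta y\|)=O(\sigma/\ell).$$
Hence $(y',U')$ is a patch of radius $\sigma/5$ in $o+W'$. For $v\in W'$, we also have $\|\Pi_{U'}v\|=O(\|\Pi_Uv\|)$.

Finally, let $y''=y'-\Pi_{U'}y'$. If $\|y''\|\le\mu$, subtract $y''$ from $y'$. Otherwise, add its span to $U'$. Either way, the radius is at least $\mu$, the center lies in the resulting space $U''$, and
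$$\|\Pi_{U''}v\|^2=O(\ell^2)\big(\|\Pi_Uv\|^2+\langle y,v\rangle^2\big)\quad\text{for }v\in W'.$$
We draw clean patches in proportion to their weights. Since $v^\top Mv\le2\ell^{24}\|v\|^2/k$ on $W'$, the bound on the expected projection follows. ∎

## 5 Making Many Rows Tight at Once

We now work inside the slice of Theorem 2. Move $o$ to the origin, project the rows onto the slice, and rescale them to right-hand side $1$. We keep the names $P$ and $a_i$, and now have $\|a_i\|\le2$. Every patch satisfies
$$\langle a_i,y\rangle+\mu\|a_i-\Pi_Ua_i\|\le1\quad\text{for all }i,\tag{5}$$
and its tight row lies in $U$.

### 5.1 Sampling Nearly Orthogonal Patches

Draw $s$ independent patches $(y_c,U_c)$, where $s\kappa\le\ell^{-9}$. Write $\Pi_c=\Pi_{U_c}$ and set $\theta=\ell^{-3}$.

Two samples $b\ne c$ *overlap* if $\|\Pi_b\Pi_c\|_F>\theta$. Let $S$ be the set of samples that overlap no other. Let the columns of $B_c$ be an orthonormal basis of $U_c$. Concatenate these matrices for $c\in S$ to a matrix $B$, and put $G=B^\top B$.

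**Lemma 4.** *With probability $1-o(1)$, the following hold.*

1. *$|S|\ge s/2$.*
2. *$\|G-\mathrm{Id}\|\le\ell^{-3/2}$.*
3. *Every vector $f$ of the form $a_i$ or $a_i-\Pi_ba_i$ satisfies $\sum_c\min(\|\Pi_cf\|^2,\theta^2\|f\|^2)=O(\theta^2\ell)\|f\|^2$.*

*Proof.* Given sample $c$, we have $\mathbf E\|\Pi_b\Pi_c\|_F^2\le\kappa\dim U_c=O(\kappa\ell)$. Hence $c\notin S$ has probability $O(s\kappa\ell/\theta^2)=o(1)$, which gives the first claim. The third claim follows from (F4) and a union bound. For $f=a_i-\Pi_ba_i$, we condition on sample $b$ and note that $\Pi_bf=0$.

For the second claim, (F4) shows that the following event $\mathcal E$ has probability $1-o(1)$ for a suitable constant $C$:
$$\Big\|\sum_b\Pi_b\Big\|\le C\ell\qquad\text{and}\qquad\sum_{b\ne c}\min(\|\Pi_b\Pi_c\|_F^2,\theta^2)\le C\theta^2\ell\quad\text{for all }c.$$
For $J\subseteq1..s$, let $G_J$ keep the blocks of $G$ with row index in $J$ and column index outside $J$, and let it be zero elsewhere. The average of $G_J$ over all $J$ is $(G-\mathrm{Id})/4$.

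Fix $J$ and condition on the samples in $J$. We may assume $\|\sum_{b\in J}\Pi_b\|\le C\ell$, since otherwise $\mathcal E$ fails. For $c\notin J$, stack the blocks $B_b^\top B_c$, $b\in J$, to a matrix $F_c$. Put $Z_c=F_cF_c^\top$ if $\|F_c\|^2\le C\theta^2\ell$, and $Z_c=0$ otherwise.

These matrices are independent and satisfy $\|\mathbf EZ_c\|\le C\kappa\ell$. By (F4), $\mathbf E\|\sum_cZ_c\|=O(\theta^2\ell^2)$. On $\mathcal E$, no $c\in S$ is truncated, so $\|G_J\|^2\le\|\sum_cZ_c\|$. Therefore
$$\mathbf E\big[\|G-\mathrm{Id}\|\,\mathbf 1_{\mathcal E}\big]=O(\theta\ell)=O(\ell^{-2}),$$
and Markov's inequality completes the proof. ∎

### 5.2 Reduction to Two Variables per Inequality

Sample $c$ *sees* a vector $f$ if $\|\Pi_cf\|>\theta\|f\|$. For fixed $f$, this has probability at most $\kappa/\theta^2$. Row $i$ is *linked* to a pair $(b,c)$ of distinct samples if $b$ sees $a_i$ and $c$ sees $a_i-\Pi_ba_i$. The expected number of such *links* $(i,b,c)$ is at most
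$$ns^2\kappa^2/\theta^4.\tag{6}$$

A linked row may have arbitrarily small slack when two patches are used together. We therefore replace each $y_c$ by a nearby vector $r_c$ that has exactly no effect on the rows linked to other pairs.

**Lemma 5.** *Let $s\kappa\le n^{-1/3}\ell^{-7}$. With probability $1-o(1)$, a fast computation yields vectors $r_c$, $c\in S$, with the following properties.*

1. *$\Pi_cr_c=y_c$, $\Pi_br_c=0$ for $b\in S\setminus\{c\}$, and $\|r_c-y_c\|\le\mu/2$.*
2. *Every linked row is orthogonal to all but at most two of the $r_c$.*
3. *For every other row $i$, there is a vector $f_i$, equal to $a_i$ or to $a_i-\Pi_ba_i$ for some $b\in S$, with $\sum_{c\in S}\langle f_i,r_c\rangle^2=O(\theta^2\ell)\|f_i\|^2$.*

*Proof.* For $c\in1..s$, let $X_c$ be the sum of the spaces $U_b$ over all $b\ne c$ that overlap no sample except possibly $c$. Let $V_c$ be spanned by $X_c$ and by all rows linked to a pair that does not contain $c$. Put
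$$Q_c=V_c\ominus X_c,\qquad\xi_c=\|\Pi_{Q_c}\Pi_c\|_F.$$
The space $Q_c$ is independent of sample $c$, so $\mathbf E\xi_c^2\le\kappa\,\mathbf E\dim Q_c$. By (6),
$$\mathbf E\sum_c\xi_c^2\le n(s\kappa)^3/\theta^4\le\ell^{-9}.$$
We may thus assume that $\sum_c\xi_c^2\le\theta^2$ and that the conclusions of Lemma 4 hold.

Let $c\in S$. Then $X_c=\sum_{b\in S\setminus\{c\}}U_b$. Write $y_c=B\hat y_c$ with $\hat y_c$ supported on block $c$, and set $r_c^0=BG^{-1}\hat y_c$. Since $B^\top r_c^0=\hat y_c$, this vector has the projections required in the first claim. Also, $\|r_c^0-y_c\|=O(\ell^{-3/2})$. The $\hat y_c$ have disjoint supports and norm at most $3$, so for every $f$,
$$\sum_{c\in S}\langle f,r_c^0\rangle^2\le9\|G^{-1}B^\top f\|^2=O\Big(\sum_{c\in S}\|\Pi_cf\|^2\Big).\tag{7}$$

Let $X$ be the column space of $B$. For $v\in Q_c$, only block $c$ of $B^\top v$ can be nonzero. Hence $\|\Pi_Xv\|\le2\xi_c\|v\|$. This has two consequences. First, $\|\Pi_{Q_c}r_c^0\|=O(\xi_c)$, because $r_c^0\in X$. Second, the map $\Pi_{Q_c}:X^\perp\to Q_c$ has a right inverse of norm at most $2$.

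We can therefore compute $e_c\in X^\perp$ with $\|e_c\|=O(\xi_c)$ such that $r_c=r_c^0+e_c$ is orthogonal to $Q_c$, and hence to $V_c$. This proves the first two claims.

For the third claim, take $f_i=a_i$ if no sample in $S$ sees $a_i$. Otherwise, take $f_i=a_i-\Pi_ba_i$ for a sample $b\in S$ that sees $a_i$. As the row is not linked, no sample in $S$ sees $f_i$. Now combine (7), Lemma 4(3), and $\sum_c\|e_c\|^2=O(\theta^2)$. ∎

### 5.3 Choosing the Step Lengths

We look for a point $z=\sum_{c\in S}t_cr_c$. The linked rows form a system with two variables per inequality, which we satisfy explicitly. We satisfy all other rows by giving each $t_c$ conditional mean zero.

Values of two variables $t_b,t_c$ are *compatible* if $t_br_b+t_cr_c$ satisfies all linked rows. Let $q=\mu/16$. Then
$$t_b\in[-2q,1]\ \text{ and }\ |t_c|\le2q\quad\Longrightarrow\quad t_br_b+t_cr_c\in P.\tag{8}$$
Indeed, for $t_b=1$, the point differs from $y_b$ by a vector orthogonal to $U_b$ of length at most $\mu/2+8q=\mu$. For $t_b=-2q$, its length is at most $\mu$. Convexity covers the values in between. By (8) and convexity, a compatible pair in $[0,1]^2$ stays compatible when either value decreases toward zero.

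Initially, all variables are *open*. The *cap* $h_c$ of an open variable is the largest value in $[0,1]$ that is compatible with all variables raised so far. To *close* $c$, we toss a fresh coin. With probability $q$ we *raise* it by setting $t_c=h_c$. Otherwise we set $t_c=-qh_c/(1-q)$.

Two open variables are adjacent in the *conflict graph* if their caps are not compatible. Caps never increase, so edges only disappear.

**Algorithm 2.** While the conflict graph has an edge, do the following.

1. Let $D$ be its maximum degree, rounded up to a power of two.
2. Mark each open variable independently with probability $1/(4D)$.
3. Close every marked variable that has no marked neighbor, and update the caps.

Then close all remaining variables.

**Theorem 6.** *If $k\ge n^{1/3}\ell^{37}$, then with probability $1-o(1)$ a fast computation finds a point of $P$ whose tight rows have rank $\Omega(k/(n^{1/3}\ell^{35}))$.*

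*Proof.* Apply Theorem 2, then Lemma 5 with $s=\lfloor k/(n^{1/3}\ell^{34})\rfloor\ge\ell^2$, and then Algorithm 2.

*Number of rounds.* Consider an open variable $b$ of degree greater than $D/2$. Order its neighbors by the cap that raising them would impose on $b$, smallest first. Let $L$ consist of the first $\lceil\deg(b)/2\rceil$ neighbors. If a member of $L$ is raised, $b$ loses that neighbor and all neighbors outside $L$. Its degree is then at most $D/2$.

For $c\in L$, consider the event that $c$ is marked, no other member of $L$ and no neighbor of $c$ is marked, and the coin raises $c$. These events are disjoint, and each has probability at least $q/(8D)$. Since $|L|\ge D/4$, one of them occurs with probability at least $q/32$. By a union bound, $D$ halves within $O(\ell/q)$ rounds with probability $1-1/n$. Hence $O(\ell^3)$ rounds suffice with probability $1-o(1)$, and we abort after that many.

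*Linked rows.* Any two raised variables are compatible. If they were raised in different rounds, this follows from the definition of caps. If they were raised together, they were not adjacent. All other pairs are compatible by (8). By Lemma 5(2), $z$ satisfies every linked row.

*Other rows.* Each variable is closed once. Given the past, its value has mean zero and absolute value at most one. The Azuma–Hoeffding argument and Lemma 5(3) give
$$\mathbf P\big[\langle f_i,z\rangle>\mu\|f_i\|\big]\le\exp\big(-\Omega(\mu^2/(\theta^2\ell))\big)=e^{-\Omega(\ell^3)}.$$
So assume $\langle f_i,z\rangle\le\mu\|f_i\|$ for all these rows. If $f_i=a_i$, the row holds. Otherwise, $\Pi_bz=t_by_b$ yields
$$\langle a_i,z\rangle\le t_b\langle a_i,y_b\rangle+\mu\|a_i-\Pi_ba_i\|.$$
The right-hand side is affine in $t_b\in[-2q,1]$. At $t_b=1$ it is at most $1$ by (5). At $t_b=-2q$ it is at most $12q+2\mu<1$. Thus $z\in P$.

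*Rank.* The number of raised variables is binomial with parameters $|S|$ and $q$. Since $qs=\Omega(\ell)$, it is at least $qs/4$ with probability $1-o(1)$. We assign a tight row to each raised variable $c$.

If $t_c=1$, take the tight row of patch $c$. It lies in $U_c$, so it depends on $t_c$ alone. If $t_c<1$, the cap was imposed by a variable $b$ raised in an earlier round. Some linked row is then tight at $t_br_b+t_cr_c$ and has a positive coefficient on $t_c$. Its coefficient on $t_b$ is nonzero because $r_c\in P$. By Lemma 5(2), it depends on no further variable and is tight at $z$.

Ordered by closing time, the assigned rows form a triangular system with nonzero diagonal on the raised variables. They are therefore linearly independent, and so are the original rows before projection onto the slice. ∎

## 6 Vertices and Basic Solutions (Problems CAR–V, CAR–B, and CAR–O)

A *phase* computes the normal form at the current point and applies Theorem 6. It then checks that the new point is feasible and that the tight rows have the promised rank. If anything fails, we keep the old point. We run phases while $k\ge n^{1/3}\ell^{37}$ and finish with classical steps.

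**Theorem 7.** *Problem CAR–V has a Las Vegas algorithm with polynomial work and span $\tilde O(n^{1/3})$. Problems CAR–B and CAR–O have Las Vegas algorithms with polynomial work and span $\tilde O(d^{1/3})$. The bounds hold in expectation and with high probability.*

*Proof.* Regardless of the past, a phase succeeds with probability at least $1/2$. A success multiplies $k$ by $1-\Omega(1/(n^{1/3}\ell^{35}))$, so $O(n^{1/3}\ell^{36})$ successes suffice. By a Chernoff bound, $O(n^{1/3}\ell^{36}+\ln(1/\beta))$ phases achieve this with probability $1-\beta$. At most $n^{1/3}\ell^{37}$ classical steps follow. This solves CAR–V.

The reductions of $x$ form a polyhedron without lines, and its vertices are the basic reductions. For at most $4d$ columns, CAR–B is thus an instance of CAR–V with $n=4d$. For longer inputs, split the support into blocks of at most $4d$ columns and reduce all blocks in parallel. Then merge the resulting supports in pairs and repeat. This preserves $Ax$ and takes $O(\log N)$ levels. Taking $\beta=N^{-O(1)}$ allows a union bound over all blocks.

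For CAR–O, append the objective to $A$ as an additional row and solve CAR–B. On the resulting support, the kernel of $A$ has dimension at most one. If it is nontrivial, the objective is not constant along it. Moving in the direction of decreasing cost either reaches a basic reduction or yields the required ray. ∎

In particular, any optimal solution of a linear program with $d$ equations can be turned into an optimal vertex in span $\tilde O(d^{1/3})$. Within the same bound, a finitely supported probability measure can be reduced to $d+1$ of its atoms while preserving $d$ prescribed expectations.

## 7 Nearly Basic Solutions (Problem CAR–S)

While $k$ is close to $n$, links are rare enough that we can simply discard the samples involved. No corrections $e_c$ are needed, and we can draw more samples.

**Theorem 8.** *Problem CAR–S has a Las Vegas algorithm with polynomial work and span $\tilde O(1/\varepsilon)$, in expectation and with high probability.*

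*Proof.* Since $(1+\varepsilon)d\le2d$, the merging scheme of Theorem 7 still applies, and we may take $n=4d$. The support has size at most $d+k$, so we can stop once $k\le\varepsilon d$.

Use $s=\lfloor k^2/(n\ell^{67})\rfloor$ samples per phase, and suppose first that $s\ge\ell^2$. Lemma 4 applies because $s\kappa\le\ell^{-40}$. By (6), the expected number of links is at most $s/\ell$. Remove from $S$ all samples that occur in a link. With probability $1-o(1)$, at least $s/3$ samples remain. Their Gram matrix is a principal submatrix of $G$ and still satisfies Lemma 4(2).

Construct the vectors $r_c=r_c^0$ from the remaining samples. They satisfy Lemma 5(1). If a remaining sample $b$ sees $a_i$, then no sample sees $a_i-\Pi_ba_i$. By (7), the conclusion of Lemma 5(3) thus holds for every row.

Close all variables with cap $1$. The last two parts of the proof of Theorem 6 give a feasible point whose tight rows have rank $\Omega(s/\ell)$. Halving $k$ therefore takes $\tilde O(n/k)$ phases. Summing over the halvings down to $\varepsilon d$ gives $\tilde O(1/\varepsilon)$.

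If $s<\ell^2$ while $k>\varepsilon d$, then $k=\tilde O(n/k)=\tilde O(1/\varepsilon)$, and classical steps finish within the bound. ∎

## 8 Conclusions and Future Work

Exact Carathéodory reduction does not need a linear number of dependent steps. Span $\tilde O(d^{1/3})$ suffices for a basic solution, and polylogarithmic span suffices to come within any constant factor greater than one of Carathéodory's bound.

The main remaining question is whether CAR–B can be solved in polylogarithmic span. Our method loses its advantage near $k=n^{1/3}$, where inequalities that involve three patches stop being rare. Going further appears to require a replacement for the conflict graph of Section 5.3. We have also not analyzed the bit complexity of the algorithm or tried to reduce its work, which is dominated by estimating the cells in Section 4.
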